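# Centred renormalisation of the generalised KPZ equation: chain rule and Itô isometry in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We renormalise the generalised KPZ equation by requiring its small-noise expansion to have mean zero in normal coordinates. This gives explicit covariant counterterms and selects one solution, for every target dimension and every number of noises. That solution obeys the chain rule. In one space dimension it extends the Itô solution for white-in-time noise, up to the variance blow-up threshold. For a general class of Gaussian noises we show that the Itô isometry holds if and only if the noise is space-time white. We also characterise the geometric counterterms in every target dimension, and compute the dimensions of the high-dimensional Itô spaces at every order.

## 1. Introduction

We consider $u:\mathbb R_+\times\mathbb T^n\to\mathbb R^d$ solving

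$$\partial_tu=\Delta u+\sum_{a=1}^n\Gamma(u)(\partial_au,\partial_au)+\sum_{a=1}^nK_a(u)\partial_au+h(u)+\sum_{i=1}^m\sigma_i(u)\xi_i. \tag{1}$$

The coefficients are smooth and $\Gamma$ is symmetric. We call $F=(\Gamma,K,h,\sigma)$ a *system*. A diffeomorphism $\varphi$ of $\mathbb R^d$ acts on $K,h,\sigma$ as tensors, and on $\Gamma$ as the Christoffel symbols of $\nabla_XY=DY(X)+\Gamma(X,Y)$.

A notion of solution $V$ satisfies the **chain rule** if $\varphi\circ V(F,u_0)=V(\varphi_*F,\varphi\circ u_0)$. It satisfies the **Itô isometry** if its law depends on $\sigma$ only through $g=\sum_i\sigma_i\otimes\sigma_i$.

### 1.1 Previous results

The following results concern $n=1$.

* For space-time white noise, Bruned, Gabriel, Hairer and Zambotti [BGHZ] construct solutions with both symmetries. For large $d,m$ the remaining freedom has dimension 2. Only trees with at most four noises occur. The identification with the Itô solution for white noise goes back to Hairer and Pardoux [HP].
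* Bruned and Dotsenko [BD] obtain solutions with the chain rule in the subcritical regime. For large $d$ they show that the geometric counterterms are spanned by iterated covariant derivatives, and count them. They pose the characterisation in small dimensions as an open problem. See [Br] for a survey.
* Bellingeri and Bruned [BB, Theorem 1.1] treat $d=m=1$. They obtain a family of solutions with the chain rule whose dimension grows as the noise gets rougher. They omit intermediate dimensions, where multi-indices have no combinatorial analogue [BL]. They list the Itô isometry in high dimension beyond white noise as open.

### 1.2 Definitions

**Trees.** A *tree* is rooted and has two kinds of vertices.

* A noise vertex has a colour $i\le m$ and $j\ge0$ children. It stands for $D^j\sigma_i$.
* A $\Gamma$-vertex has two distinguished ("thick") children and $j\geq 0$ others. It stands for $D^j\Gamma$.

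Contraction along the edges gives a vector field $\Upsilon\tau=\Upsilon_{\Gamma,\sigma}\tau$. Let $\mathcal T_N$ be the span of the finitely many trees with $N$ noise vertices. It does not depend on $d$.

A *word* is an iterated covariant derivative, such as $\nabla_{\nabla_{\sigma_1}\sigma_2}\sigma_1$. Every word is a linear combination of trees. We call $v$ *geometric in dimension $d$* if $\varphi_*\Upsilon_{\Gamma,\sigma}v=\Upsilon_{\varphi_*\Gamma,\varphi_*\sigma}v$ for all $\Gamma,\sigma,\varphi$ on $\mathbb R^d$.

Fix an irrational $\delta\in(0,1)$. Put $M=\lfloor2/\delta\rfloor$ and $\mathcal T=\bigoplus_{N=2}^M\mathcal T_N$. For $c\in\mathcal T$, write $c_N$ for its components and $c_{<k}=\sum_{N<k}c_N$. Let $F+c$ be the system $F$ with $h$ replaced by $h+\Upsilon_{\Gamma,\sigma}c$.

**Noises.** Let $\xi^\varepsilon$ be the parabolic mollification of $\xi$ by a smooth, compactly supported mollifier that is even in $x$. Let $S_\varepsilon(F,u_0)$ be the classical solution of (1) driven by $\xi^\varepsilon$. We call $\xi$ *admissible* if:

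* it is stationary, centred, and invariant in law under $x\mapsto-x$;
* the BPHZ models of $\xi^\varepsilon$, with noise degree $\delta-2$, converge in all moments to a limit independent of the mollifier.

The second condition is the probabilistic input used in [BB, BD]. It holds for large classes of non-Gaussian noises [CH, HS].

The following class **(G)** is admissible [HS, BH]. The $\xi_i$ are independent copies of a nonzero centred stationary Gaussian field whose spectral density $Q$ is even in $k$ and satisfies

$$Q(\omega,k)\lesssim(1+|\omega|+|k|^2)^{\beta},\qquad \max\Big(0,\frac12-\frac n4\Big)<\delta<1-\frac n2-\beta .$$

For $n\ge2$ this allows every subcritical exponent. For $n=1$ it allows every $\beta<1/4$. At $\beta=1/4$ variances blow up [H24, DG].

**Solutions.** Let $V^0$ be the BPHZ solution and put $V^b(F,u_0)=V^0(F+b,u_0)$. We call $(V^b)_{b\in\mathcal T}$ *the family* of renormalised solutions.

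Let $\log_p$ be the inverse, near $p$, of the exponential map of $\Gamma$. Extend it to a bounded measurable function, and give it the value $0$ after blow-up.

**Definition.** A notion of solution $V$ is *centred* if, for all $d,\Gamma,\sigma$ and all constant initial data $p$, the solutions $u^r=V((\Gamma,0,0,r\sigma),p)$ satisfy
$$\mathbb E\log_pu^r(1,0)=O(r^{M+1})\qquad(r\downarrow0).$$

### 1.3 Results

**Theorem 1.** Let $n,m\ge1$ and let $\xi$ be admissible. For each $\varepsilon$ there is a unique $C_\varepsilon\in\mathcal T$ for which $S_\varepsilon(F+C_\varepsilon,u_0)$ is centred. It is given by the recursion (7) and is a linear combination of words. Moreover:

(a) For every $d$, $F$ and Hölder continuous $u_0$, the solutions $S_\varepsilon(F+C_\varepsilon,u_0)$ converge in probability, up to blow-up, to a limit $U(F,u_0)$ independent of the mollifier. The limit $U$ is the only centred member of the family.

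(b) $U$ satisfies the chain rule almost surely. For $a\in\mathcal T$, the solution $U(F+a,u_0)$ satisfies the chain rule in dimension $d$ if and only if $a$ is geometric in dimension $d$.

(c) If $O$ is a matrix such that $O\xi$ has the law of $\xi$, then $U$ has the same law for $\sigma$ and $\sigma O$.

**Theorem 2.** Let $\xi$ be in class (G).

(a) Let $n=1$ and let $\xi$ be white in time, that is, $Q=Q(k)$. If $\Gamma=0$ and $u_0$ is smooth, then $U(F,u_0)$ is the limit in probability of the Itô solutions driven by the spatial Fourier truncations of $\xi$. For $d=1$, every member of the family with this property and the chain rule coincides with $U$.

(b) If $\xi$ is space-time white noise on $\mathbb R\times\mathbb T$, with the usual choice $\delta>2/5$, then $U$ satisfies the Itô isometry. If $Q$ is not constant, then no member of the family satisfies it, for any $d,m\ge1$.

For the high-dimensional Itô problem we use the spaces of [BGHZ]. Let $\mathcal P_k$ be spanned by trees with $2k$ uncoloured noise vertices matched in pairs. Each pair is evaluated by summing over a common colour. Let $\mathcal I_k\subset\mathcal P_k$ consist of the elements whose evaluation depends only on $(\Gamma,g)$, for all $d,m$. Let $\mathcal G_k\subset\mathcal P_k$ consist of those that are geometric for all $d,m$.

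For $\theta\in\{0,1\}$ and commuting variables $t,\mathsf p_j,\mathsf q_j$, set

$$H=\exp\sum_{j\ge1}\frac{\mathsf q_j}j,\qquad E=t\,\frac{\mathsf p_1^2+\mathsf p_2}2\,H+\mathsf p_1\Big(\frac{\mathsf q_1^2+\mathsf q_2}2\,H-\theta\,(H-1-\mathsf q_1)\Big).$$

Obtain $E^{[j]}$ by substituting $t\mapsto t^j$, $\mathsf p_i\mapsto\mathsf p_{ij}$, $\mathsf q_i\mapsto\mathsf q_{ij}$. Obtain the operator $\mathcal D_\theta$ from $\exp(-\sum_jE^{[j]}/j)$ by writing the $\mathsf q$'s on the right and replacing $\mathsf q_i$ by $i\,\partial/\partial\mathsf p_i$.

**Theorem 3.**

(a) For all $d,m,N$, an element of $\mathcal T_N$ is geometric in dimension $d$ if and only if it has the same evaluation on $\mathbb R^d$ as a linear combination of words.

(b) The coefficient of $t^k\mathsf p_1$ in $\sum_{j<3k}(1-\mathcal D_\theta)^j\,1$ equals $\dim\mathcal I_k$ for $\theta=0$, and $\dim(\mathcal I_k\cap\mathcal G_k)$ for $\theta=1$. The latter dimension is $0,2,37$ for $k=1,2,3$.

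**What is new.** The existence of *some* solution with the chain rule was known for $n=1$. Theorem 1 gives explicit constants and a selection rule compatible with the symmetries, for all $n,d,m$.

Theorem 2(a) extends [HP] to rougher noise. For white-in-time noise it removes every free parameter from [BB, Theorem 1.1]. Theorems 2(b) and 3(b) settle the analytic and algebraic forms of the open Itô problem. Theorem 3(a) answers the characterisation problem of [BD].

Theorem 2(b) also shows that item 3 of [BB, Theorem 1.1] must be read as invariance under $\sigma\mapsto-\sigma$, which is contained in Theorem 1(c). The sign relating two smooth square roots of one function need not be constant.

Two limitations remain. The time $1$ in the centring condition is a choice of reference scale, although for $d=1$ the characterisation in Theorem 2(a) does not involve it. Also, we give no closed formula for the dimension of the geometric space at intermediate $d$.

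**Ideas used.** Centring in normal coordinates is modelled on exponential barycentres [EM] and on the background field method [Fr]. Reduction to normal coordinates is classical [KMS]. Controlling renormalisation constants by a small-noise limit, and merging paired vertices, come from [BGHZ]. The inclusion–exclusion over sinks follows Robinson [Ro].

## 2. Input from regularity structures

Fix $0<\eta<\delta$. Solutions are continuous paths, defined up to blow-up, in the closure of the smooth functions in $C^\eta(\mathbb T^n)$. Convergence means uniform convergence on compact subintervals of the lifetime of the limit.

All components of (1) use the same heat kernel, so one regularity structure serves for all $d$. Let $Z_0$ be the lift of the zero noise. Let $\|Z\|$ be the usual distance from a model $Z$ to $Z_0$, taken on a fixed compact time interval that determines solutions on $[0,1]$.

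**(R1)** There is a solution map $\mathcal S(F,u_0,Z)$, continuous in $(u_0,Z)$ [H14, §7], [BCCH]. It is also jointly continuous in finitely many parameters on which $F$ depends smoothly, since these can be added as constant components of $u$.

**(R2)** By its fixed point definition, $\mathcal S$ commutes with invertible affine changes of target coordinates and with products of systems. So does the operation $F\mapsto F+b$.

Let $Z_\lambda$ be the model obtained by multiplying each noise by $\lambda$. Replacing $Z$ by $Z_\lambda$ has the same effect on $\mathcal S$ as replacing $\sigma$ by $\lambda\sigma$. For $\lambda\in[0,1]$ we have $\|Z_\lambda\|\le\lambda\|Z\|$. Indeed, each component of a model either agrees with that of $Z_0$ or is homogeneous of positive degree in the noise.

**(R3)** Let $Z^\varepsilon$ be the BPHZ model of $\xi^\varepsilon$. There is $c_\varepsilon\in\mathcal T$, independent of $d$ and $F$, such that $\mathcal S(F,u_0,Z^\varepsilon)=S_\varepsilon(F+c_\varepsilon,u_0)$ [BHZ, BCCH].

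We recall why only $\mathcal T$ occurs. A general symbol with $N$ noises has degree $N\delta-2+\nu$. Here $\nu$ is its polynomial degree plus the number of thick edges missing at its non-noise vertices. Negative degree forces $\nu\le1$ and $N\le M$. Symbols with $\nu=1$ are odd under $x\mapsto-x$, so their constants vanish. Those with $\nu=0$ give our trees, and the constant for $N=1$ vanishes because $\xi$ is centred.

Write $Z^\xi=\lim Z^\varepsilon$, so that $V^b(F,u_0)=\mathcal S(F+b,u_0,Z^\xi)$. Theorem 2 uses two further results.

**(R4)** BPHZ models converge in all moments along convergent sequences of noises that satisfy a uniform spectral gap inequality [BH, §6.1]; see also [HS]. We use this only for the spatial Fourier truncations $\xi^{(j)}$ of a noise in class (G), where it gives $Z^{\xi^{(j)}}\to Z^\xi$.

**(R5)** For space-time white noise on $\mathbb R\times\mathbb T$, some member of the family satisfies the Itô isometry in every dimension [BGHZ, Theorem 1.2 and §3].

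## 3. Normal coordinates

**Lemma 4.** Distinct trees have linearly independent evaluations when $d$ is large. The same holds for paired trees when $d,m$ are large. It remains true if we allow arbitrary contraction graphs with one free output, possibly with cycles.

*Proof.* The evaluation at $0$ is a polynomial with nonnegative coefficients in the derivatives of $\Gamma$ and $\sigma$ at $0$. These derivatives are independent variables. Give the outputs of the vertices distinct coordinate indices, and give distinct pairs distinct colours. The graph can be reconstructed from the resulting monomial, so this monomial occurs in the evaluation of no other graph. ∎

Put $\psi=\log_p$, so that $D\psi(p)$ is the identity. For vector fields $X_1,\dots,X_l$, define

$$A_l(X_1,\dots,X_l)(p)=D^{l-1}(\psi_*X_l)(0)\big(X_1(p),\dots,X_{l-1}(p)\big),$$
$$B_l(X_1,\dots,X_l)(p)=D^{l-2}(\psi_*\Gamma)(0)\big(X_1(p),\dots,X_{l-2}(p)\big)\big(X_{l-1}(p),X_l(p)\big).$$

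**Lemma 5.** Each $A_l$ and $B_l$ is a linear combination of multilinear words in its arguments, with coefficients independent of $d$ and $\Gamma$.

*Proof.* Let $\mathcal W$ be the class of such combinations. It is closed under composition and under permutation of arguments. We use induction on $l$, starting from $A_1=X_1$.

Expand $\nabla_{X_1}\cdots\nabla_{X_{l-1}}X_l$ into trees. Since it is a vector field, we may evaluate it at $p$ in the chart $\psi$. Each tree then becomes a composite of $A$'s and $B$'s.

Exactly two trees of height one occur, each with coefficient one, and they give $A_l$ and $B_l$. Every other tree involves only operations with fewer than $l$ arguments. Hence $A_l+B_l\in\mathcal W$.

Now $A_l$ is symmetric in its first $l-1$ arguments, so $B_l$ is too, modulo $\mathcal W$. Also, $B_l$ is symmetric in its last two arguments. Thus $B_l$ equals its total symmetrisation modulo $\mathcal W$.

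That symmetrisation is zero, because rays are geodesics in the chart $\psi$ and so $(\psi_*\Gamma)(y)(y,y)=0$. Therefore $B_l\in\mathcal W$, and then $A_l\in\mathcal W$. ∎

Replace each vertex of a tree by the corresponding $A_l$ or $B_l$. By Lemma 5 this defines a linear map $P:\mathcal T_N\to\mathcal T_N$, with values in the span of the words, such that

$$\Upsilon_{\Gamma,\sigma}(Pv)(p)=\Upsilon_{\psi_*\Gamma,\psi_*\sigma}(v)(0),\qquad\psi=\log_p. \tag{2}$$

The same construction defines $P$ on $\mathcal P_k$.

**Proof of Theorem 3(a).** Words are geometric. Conversely, let $v$ be geometric in dimension $d$. The germ of $\log_p$ extends to a diffeomorphism of $\mathbb R^d$: cut off its nonlinear part in a small ball. The right side of (2) therefore equals $\Upsilon_{\Gamma,\sigma}v(p)$. So $v$ and $Pv$ have the same evaluation on $\mathbb R^d$. ∎

If $v$ is geometric in every dimension, Lemma 4 now gives $v=Pv$.

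## 4. The small-noise expansion

The Taylor coefficients of the solution in the noise strength solve an equation of the form (1) in a larger dimension. So does the Taylor remainder. This lets us deduce all the estimates we need from (R1) and (R2).

Fix $\Gamma,\sigma,p$. For $y\in(\mathbb R^d)^M$ put $y(r)=\sum_{k=1}^Mr^ky_k$. Let $[\,\cdot\,]_k$ denote the $k$-th Taylor coefficient at $r=0$. Define the *expanded system* $\hat F=(\hat\Gamma,0,0,\hat\sigma)$ on $(\mathbb R^d)^M$ by

$$\hat\Gamma_k(y)(a,a')=\big[\Gamma(p+y(r))(a(r),a'(r))\big]_k,\qquad\hat\sigma_{i,k}(y)=\big[r\sigma_i(p+y(r))\big]_k .$$

Differentiation in $y$ commutes with taking Taylor coefficients. By induction on the tree $\tau\in\mathcal T_N$,

$$(\Upsilon_{\hat\Gamma,\hat\sigma}\tau)_k(y)=\big[r^N\Upsilon_{\Gamma,\sigma}\tau(p+y(r))\big]_k. \tag{3}$$

Give $\mathcal T$ the Euclidean norm of the tree basis.

**Lemma 6.** There is $\kappa\in(0,1)$, depending only on $\Gamma,\sigma,p$, with the following property. For any model $Z$ and any $b\in\mathcal T$, put
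$$R=\frac{1+|b|+\|Z\|}{\kappa},\qquad y=\mathcal S(\hat F+b,0,Z),\qquad u^r=\mathcal S((\Gamma,0,0,r\sigma)+b,p,Z).$$
If $0<r\le\kappa/R$, then $y$ and $u^r$ exist on $[0,1]$, and there
$$|y_k|\le R^k,\qquad|u^r-p-y(r)|\le(rR)^{M+1}.$$

*Proof.* Take the product of $\hat F$ and $(\Gamma,0,0,r\sigma)$, with variables $(y,u)$. Make the affine change of variables
$$z=r^{-M-1}(u-p-y(r)),$$
and call the resulting system in $(y,z)$ by the name $F^{(r)}$.

Each coefficient of its $z$-component is $r^{-M-1}$ times a smooth function of $(r,y,z)$. By the definition of $\hat F$, that function vanishes to order $M+1$ at $r=0$. Hence $F^{(r)}$ extends smoothly to $r=0$.

The solution $\mathcal S(F^{(0)},0,Z_0)$ is identically zero. By (R1) there is $\kappa$ such that $\mathcal S(F^{(s)}+b',0,Z')$ exists on $[0,1]$ and is bounded by $1$ whenever $|s|,|b'|,\|Z'\|\le\kappa$.

Let $\lambda=1/R$ and $\Lambda(y,z)=((\lambda^ky_k)_k,\lambda^{M+1}z)$. On the $y$ variables, $\Lambda$ is the substitution $y(r)\mapsto y(\lambda r)$. It therefore maps $F^{(r)}$ to the system $F^{(r/\lambda)}$ with its noise coefficients multiplied by $\lambda$. By (R2),
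$$\Lambda\,\mathcal S(F^{(r)}+b,0,Z)=\mathcal S\Big(F^{(rR)}+\sum_N\lambda^Nb_N,\;0,\;Z_\lambda\Big).$$
The right side exists on $[0,1]$ and is bounded by $1$. This gives both estimates. ∎

Define $\ell_k(b,Z)=[\log_p(p+y(r))]_k$, evaluated at $(t,x)=(1,0)$. It equals $y_k(1,0)$ plus a polynomial in the lower $y_j(1,0)$. By homogeneity, $|\ell_k|\lesssim R^k$.

When $Z=Z^\varepsilon$, put $c=b+c_\varepsilon$. By (R3) and (3), $y$ has zero initial data and solves

$$(\partial_t-\Delta)y_k=\Big[\sum_a\Gamma(p+y(r))(\partial_ay(r),\partial_ay(r))+r\sum_i\sigma_i(p+y(r))\xi_i^\varepsilon+\sum_Nr^N\Upsilon c_N(p+y(r))\Big]_k. \tag{4}$$

**Lemma 7.** Let $Z$ be $Z^\varepsilon$ or $Z^\xi$ for an admissible noise, and put $L_k(b,Z)=\mathbb E\,\ell_k(b,Z)$. Then

$$\mathbb E\log_pu^r(1,0)=\sum_{k=2}^Mr^kL_k(b,Z)+O(r^{M+1}), \tag{5}$$
$$L_k(b,Z)=\Upsilon b_k(p)+L_k(b_{<k},Z). \tag{6}$$

*Proof.* We claim that $|\log_pu^r(1,0)-\sum_{k\le M}r^k\ell_k|\lesssim(rR)^{M+1}$. When $rR$ is below a small constant, this follows from Lemma 6 and Taylor's theorem. Otherwise it follows from the boundedness of $\log_p$ and from $|\ell_k|\lesssim R^k$. Now take expectations. The term $k=1$ vanishes because the noise is centred. This proves (5).

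The right side of (4) involves only $y_1,\dots,y_{k-1}$ and $c_2,\dots,c_k$. The component $c_k$ enters only through the constant $\Upsilon c_k(p)$. Hence
$$\ell_k(b,Z^\varepsilon)=\Upsilon b_k(p)+\ell_k(b_{<k},Z^\varepsilon).$$
By (R1) and Lemma 6 this identity passes to $Z^\xi$. This proves (6). ∎

We say that $b$ *centres* $Z$ if $L_k(b,Z)=0$ for all $2\le k\le M$ and all $d,\Gamma,\sigma,p$. By (5), this means that $\mathcal S(F+b,u_0,Z)$ is centred. By (6) and Lemma 4, at most one $b$ centres $Z$.

**Lemma 8.** Let $Z^j$ and $Z$ be models as in Lemma 7, with $Z^j\to Z$ in all moments. If $b^j$ centres $Z^j$, then $b^j$ converges and its limit centres $Z$.

*Proof.* Suppose that $b^j_{<k}\to b_{<k}$, which is vacuous for $k=2$. By (R1) and Lemma 6, the variables $\ell_k(b^j_{<k},Z^j)$ converge in probability and are uniformly integrable. By (6),
$$\Upsilon b^j_k(p)=-L_k(b^j_{<k},Z^j)\longrightarrow-L_k(b_{<k},Z).$$
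By Lemma 4, the functionals $v\mapsto\Upsilon_{\Gamma,\sigma}v(p)$ separate the points of the finite-dimensional space $\mathcal T_k$. So $b^j_k$ converges to some $b_k$. Then (6) gives $L_k(b_{<k}+b_k,Z)=0$. ∎

## 5. Proof of Theorem 1

**Construction.** Write $L^\varepsilon_k(c)=L_k(c-c_\varepsilon,Z^\varepsilon)$. This quantity is computed from (4) alone, and it also satisfies (6).

Expand (4) by Taylor's formula. Differentiating a tree in the direction of another tree gives a sum of graftings. By induction,
$$y_k=\sum_\tau Y_\tau\,\Upsilon\tau(p),$$
where the sum runs over the trees with $k$ noises. The scalar fields $Y_\tau$ do not depend on $d,\Gamma,\sigma,p$. They are built from $\xi^\varepsilon$ and $c$ by finitely many products, derivatives and heat convolutions, so they have all moments.

Repeated differentiation of the geodesic equation $\ddot\gamma=-\Gamma(\gamma)(\dot\gamma,\dot\gamma)$ writes the Taylor coefficients of $\exp_p$ as universal combinations of trees of $\Gamma$-vertices. Inverting the series does the same for $\log_p$. Hence $\ell_k=\sum_\tau W_\tau(c)\,\Upsilon\tau(p)$, with integrable scalar random variables $W_\tau(c)$ independent of $d,\Gamma,\sigma,p$. Define recursively

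$$C_{\varepsilon,k}=-\sum_{\tau\text{ with }k\text{ noises}}\mathbb E\big[W_\tau(C_{\varepsilon,<k})\big]\,\tau,\qquad k=2,\dots,M. \tag{7}$$

Then $\Upsilon C_{\varepsilon,k}(p)=-L^\varepsilon_k(C_{\varepsilon,<k})$. By (6), $C_\varepsilon-c_\varepsilon$ is the unique vector that centres $Z^\varepsilon$.

For example, if $\mathcal H$ is the inverse of $\partial_t-\Delta$ with zero initial data, then
$$C_{\varepsilon,2}=-\sum_{i,j}\mathbb E\big[\mathcal H(\xi^\varepsilon_j\,\mathcal H\xi^\varepsilon_i)(1,0)\big]\,\nabla_{\sigma_i}\sigma_j .$$

**Covariance.** Suppose that $c=C_{\varepsilon,<k}$ is geometric in every dimension. By the classical chain rule, $\varphi$ maps $S_\varepsilon(F+c,p)$ to $S_\varepsilon(\varphi_*F+c,\varphi(p))$. Near $p$ we also have
$$\log^{\varphi_*\Gamma}_{\varphi(p)}\circ\,\varphi=D\varphi(p)\log^\Gamma_p.$$
By (5), $L_k^\varepsilon(c)$ transforms as a tangent vector at $p$. So $C_{\varepsilon,k}$ is geometric in every dimension. By induction $C_\varepsilon$ is geometric, and $C_\varepsilon=PC_\varepsilon$ is a combination of words.

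**(a)** By Lemma 8, $C_\varepsilon-c_\varepsilon$ converges to the unique $b^*$ that centres $Z^\xi$. By (R3) and (R1),
$$S_\varepsilon(F+C_\varepsilon,u_0)=\mathcal S(F+C_\varepsilon-c_\varepsilon,u_0,Z^\varepsilon)\longrightarrow V^{b^*}(F,u_0)=:U(F,u_0).$$
Neither $Z^\xi$ nor $b^*$ depends on the mollifier.

**(b)** The chain rule holds exactly for each $\varepsilon$, so it holds in the limit. It follows for $U(F+a,u_0)$ when $a$ is geometric in dimension $d$.

Conversely, let $V^{b^*+a}$ satisfy the chain rule in dimension $d$, and suppose that $a_{<k}$ is geometric there. Then $V^{b^*+a_{<k}}$ also satisfies the chain rule. By (5), both $L_k(b^*+a,Z^\xi)$ and $L_k(b^*+a_{<k},Z^\xi)$ transform as tangent vectors. By (6), their difference is $\Upsilon a_k(p)$. So $a_k$ is geometric in dimension $d$, and we conclude by induction.

**(c)** Suppose that $\Upsilon_{\Gamma,\sigma O}C_{\varepsilon,j}=\Upsilon_{\Gamma,\sigma}C_{\varepsilon,j}$ for $j<k$. Then the solution of (4) with $c=C_{\varepsilon,<k}$ has the same law for $\sigma$ and $\sigma O$. By (7), the identity extends to $j=k$. So the approximations have the same law for $\sigma$ and $\sigma O$, and so do their limits. ∎

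## 6. Proof of Theorem 2

### 6.1 Part (a)

**Finitely many modes.** Assume first that $\xi_i=\sum_le_l(x)\dot B^{il}(t)$ is a finite sum. Here the $e_l$ are multiples of sines and cosines, and the $B^{il}$ are independent Brownian motions. By stationarity, $\alpha=\sum_le_l(x)^2$ is constant.

We use the classical Wong–Zakai theorem for spatially smooth noise in the following form.

> Let $\Gamma=0$ and let $u_0$ be smooth. Let $F_\varepsilon$ differ from $F$ only in its drift $h_\varepsilon$, and let $h_\varepsilon\to h$ in a finite-dimensional space of smooth vector fields. Then $S_\varepsilon(F_\varepsilon,u_0)$ converges in probability to the Stratonovich solution for $F$.

We recall its reduction to the theorem for flows. By localisation, assume that the coefficients have compact support. Since the mollifier is even in $x$, we have $\xi_i^\varepsilon=\sum_le_l\dot B^{il,\varepsilon}$, where each $B^{il,\varepsilon}$ is a time mollification of $B^{il}$.

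Let $\Phi^\varepsilon_t(x,\cdot)$ be the flow of $\dot\Phi=\sum\sigma_i(\Phi)e_l(x)\dot B^{il,\varepsilon}$. It converges in probability to the Stratonovich flow, locally uniformly and together with all derivatives in $x$ and in the initial point [FV, Chapters 11 and 15]. The substitution $u=\Phi^\varepsilon_t(x,v)$ gives
$$\partial_tv=\partial_x^2v+f^\varepsilon(t,x,v,\partial_xv).$$
Here $f^\varepsilon$ is a quadratic polynomial in $\partial_xv$ whose coefficients converge in the same sense. So $v$ converges by deterministic stability, and the Itô–Wentzell formula identifies the limit.

Now put $w=-\frac\alpha2\sum_i\nabla_{\sigma_i}\sigma_i\in\mathcal T_2$. When $\Gamma=0$, the Stratonovich solution for $F+w$ is the Itô solution for $F$. It therefore suffices to prove

$$\Upsilon_{0,\sigma}C_{\varepsilon,k}\longrightarrow\Upsilon_{0,\sigma}w_k,\qquad2\le k\le M. \tag{8}$$

These vector fields lie in a finite-dimensional space, so pointwise convergence is enough.

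Assume (8) for the indices below $k$, and put $c=C_{\varepsilon,<k}+w_k$. By (3) and the Wong–Zakai theorem, $S_\varepsilon(\hat F+c,0)$ converges in probability to the Itô solution for $\hat F$. That Itô equation is triangular, has polynomial coefficients and has no drift besides the Laplacian. Its solution is therefore global and has mean zero.

The variables $y_k(1,0)$ lie in a fixed finite sum of Wiener chaoses, so their means converge too. Since $\Gamma=0$, we have $\ell_k=y_k(1,0)$. Thus $L_k^\varepsilon(c)\to0$. By (6),
$$0=L_k^\varepsilon(C_\varepsilon)=L_k^\varepsilon(c)+\Upsilon(C_{\varepsilon,k}-w_k)(p).$$
This proves (8).

**The general case.** Let $b^j$ centre $Z^{\xi^{(j)}}$. By (R4) and Lemma 8, $b^j\to b^*$. By (R1),
$$\mathcal S(F+b^j,u_0,Z^{\xi^{(j)}})\longrightarrow U(F,u_0).$$
We have just shown that the left side is the Itô solution driven by $\xi^{(j)}$.

When $K=0$, the limit itself solves the Itô equation in weak form. To see this, choose $\eta\in(\beta,\delta)$. For each test function $f$, the integrands $f\sigma_i(u)$ then converge in $H^\beta$, so the stochastic integrals converge.

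**Uniqueness for $d=1$.** Let $V^b$ have both properties in dimension one. If $\Gamma$ has compact support, then $\varphi'(u)=\exp\int_0^u\Gamma$ defines a diffeomorphism of $\mathbb R$ with $\varphi_*\Gamma=0$. So $V^b=U$ for such $\Gamma$ and smooth initial data.

By (5), (6) and induction on $k$, we get $\Upsilon_{\Gamma,\sigma}b_k=\Upsilon_{\Gamma,\sigma}b^*_k$. Here we use that, by (3), $L_k$ depends on $b$ only through the vector fields $\Upsilon_{\Gamma,\sigma}b_j$. Since $\Upsilon$ is local, the identity holds for every $\Gamma$. Hence $V^b=U$ in dimension one. ∎

### 6.2 Part (b)

**White noise.** Take $V^b$ from (R5) and put $a=b^*-b$. Suppose that $\Upsilon a_j$ depends only on $(\Gamma,g)$ for $j<k$. Then $V^{b+a_{<k}}$ satisfies the Itô isometry. By (5), $L_k(b+a_{<k},Z^\xi)$ depends only on $(\Gamma,g,p)$. Since $b^*$ centres $Z^\xi$, (6) shows that this quantity equals $-\Upsilon a_k(p)$.

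By induction, $\Upsilon a$ depends only on $(\Gamma,g)$. So $U(F,u_0)=V^b(F+a,u_0)$ satisfies the Itô isometry.

**Necessity.** Let some $V^b$ satisfy the Itô isometry in some dimension $d$. Take $\Gamma=K=h=0$, and let $v$ solve the heat equation with smooth initial data $u_0$. Let $u^r$ be the solution with noise coefficient $r\sigma$ and the same initial data.

By (R2), the pair $(v,z)$ with $z=(u^r-v)/r$ solves the system with noise coefficients $(0,\sigma_i(v+rz))$. At $r=0$ these coefficients point in the $z$ direction and do not depend on $z$. So every tree with at least two noises evaluates to zero. By (R1) and (R3), $z$ converges as $r\to0$ to the solution of
$$(\partial_t-\Delta)z=\sum_i\sigma_i(v)\xi_i.$$
Hence the law of $\sum_i\sigma_i(v)\xi_i$ at positive times depends on $\sigma$ only through $g$.

Take distinct points $(t,x)$ and $(t',x')$ with $t\ge t'>0$. For a suitable coordinate $a$, the function
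$$v(s,y)=e^{-4\pi^2s}\cos\big(2\pi(y_a-x'_a)\big)\,e_1$$
takes different values at these points. Let $\chi,\chi'$ be smooth functions on $\mathbb R^d$ with disjoint supports, equal to $1$ near the respective values. Compare
$$\sigma_1=(\chi+\chi')e_1,\qquad\bar\sigma_1=(\chi-\chi')e_1,$$
with all other noise coefficients zero. These give the same $g$.

For test functions $f,f'$ supported near the two points, equality in law gives
$$\mathbb E\,\xi_1(f)\xi_1(f')=-\mathbb E\,\xi_1(f)\xi_1(f').$$
So the covariance of $\xi_1$ is supported at the origin, and $Q$ is a polynomial. In class (G) we have $\beta<1/2$, so $Q$ grows sublinearly and is constant. ∎

For $m\ge2$ the failure does not rely on zeros of $g$. For $d=1$, the same proof works with $\sigma=(1,0)$ and $\bar\sigma=(\cos u,\sin u)$.

## 7. Proof of Theorem 3(b)

A *diagram* is a contraction graph with $\Gamma$-vertices as before and with $g$-vertices. A $g$-vertex stands for $D^jg$. It has $j$ unordered inputs and two unordered outputs. Every input is joined to an output, and the remaining outputs are *free*.

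Write $\mathsf h_a$, $\mathsf s_\lambda$ and $\mathsf p_j$ for the complete, Schur and power sum symmetric functions. We identify representations of symmetric groups with their Frobenius characteristics [Mac, Chapter I].

**Step 1. The acyclic diagrams with $k$ $g$-vertices and one free output form a basis of $\mathcal I_k$.**

Expand $g=\sum\sigma_i\otimes\sigma_i$ by the Leibniz rule. Each diagram becomes a positive combination of paired graphs, and merging the pairs in any of these graphs recovers the diagram. So distinct diagrams have disjoint expansions. An expansion consists only of trees exactly when the diagram has no directed cycle. The acyclic diagrams are therefore independent elements of $\mathcal I_k$.

Conversely, let $v\in\mathcal I_k$ and fix $\Gamma$. Then $\Upsilon v(0)$ is a polynomial $\Theta(G)$ in the derivatives at $(0,0)$ of
$$G(y,z)=\sum_i\sigma_i(y)\otimes\sigma_i(z).$$
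Let $J$ be the space of polynomial vector fields of degree at most $2L$. With $m=\dim J$, every positive semidefinite $G\in\mathrm{Sym}^2J$ occurs.

Let $G'\in\mathrm{Sym}^2J$ vanish on the diagonal $y=z$. Since $v\in\mathcal I_k$, we have $\Theta(G+sG')=\Theta(G)$ for positive definite $G$ and small $s$. This is a polynomial identity, so it holds for all $G$ and $s$.

If $\sigma$ has degree at most $L$, we may therefore replace $G(y,z)$ by $g((y+z)/2)$. This writes $\Upsilon v(0)$ as the evaluation of a fixed combination of diagrams. That combination is obtained by merging the pairs of $v$, with a factor $1/2$ for each input of a noise vertex.

Since $L$ is arbitrary, Lemma 4 shows that $v$ is the expansion of this combination. Only trees occur in $v$ and expansions are disjoint, so no cyclic diagram occurs.

**Step 2. The intersection with $\mathcal G_k$.**

The chart $\log_p$ depends only on $\Gamma$, so (2) shows that $P$ preserves $\mathcal I_k$. Also, $P$ is a projection onto $\mathcal G_k$. Hence $\mathcal I_k\cap\mathcal G_k=P\mathcal I_k$.

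Call $\Gamma$ *normal* if $\Gamma(y)(y,y)=0$ near $0$. By (2), $Pv=0$ if and only if $\Upsilon v(0)=0$ for all $\sigma$ and all normal $\Gamma$.

At a $\Gamma$-vertex with $a$ inputs, the choices of two thick inputs span the permutation module $\mathsf h_2\mathsf h_{a-2}$. Split it into its trivial part and the complement
$$\mu_a=\mathsf h_2\mathsf h_{a-2}-\mathsf h_a.$$
The trivial part evaluates to a multiple of the total symmetrisation of $D^{a-2}\Gamma$. The part $\mu_a$ kills totally symmetric tensors.

This gives a splitting $\mathcal I_k=\mathcal I'\oplus\mathcal I''$. In $\mathcal I'$ every $\Gamma$-vertex carries $\mu_a$. In $\mathcal I''$ at least one carries the trivial module.

Elements of $\mathcal I''$ vanish at $0$ for normal $\Gamma$, so $P\mathcal I''=0$. The value at $0$ of an element of $\mathcal I'$ is unchanged when we subtract from each $D^j\Gamma(0)$ its total symmetrisation. The result is the jet of a normal $\Gamma$. By Lemma 4, $P$ is therefore injective on $\mathcal I'$. So $\mathcal I_k\cap\mathcal G_k\cong\mathcal I'$.

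**Step 3. Counting.**

Let each $\Gamma$-vertex carry the module $\mathsf h_2\mathsf h_{a-2}-\theta\mathsf h_a$. Then $E$ is the characteristic of a single vertex. The variables $\mathsf p$ record outputs, the variables $\mathsf q$ record inputs, and $t$ counts $g$-vertices.

Let $f_{k,l}$ be the characteristic of the $S_l$-module of acyclic diagrams with $k$ $g$-vertices and $l$ labelled free outputs. We allow disconnected diagrams and the empty diagram. Put $f=\sum t^kf_{k,l}$. By Steps 1 and 2, we want the coefficient of $t^k\mathsf p_1$ in $f$.

A *sink* is a vertex all of whose outputs are free. Consider diagrams with $j$ marked sinks, antisymmetric in the order of the marks. Removing one mark, with alternating signs, makes these spaces a complex of $S_l$-modules.

Over each underlying graph, this complex is the augmented chain complex of the simplex on its set of sinks. A nonempty acyclic graph has a sink, so the complex is exact. It stays exact after tensoring with the vertex modules and taking coinvariants under automorphisms. The total Euler characteristic is therefore $1$, contributed by the empty diagram.

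On the other hand, a diagram with $j$ marked sinks is an arbitrary acyclic diagram together with $j$ new vertices attached to some of its free outputs. The new vertices form the $j$-th exterior power of $E$. The alternating sum of these powers is $\exp(-\sum_jE^{[j]}/j)$.

Attaching their inputs is the skewing operation $\mathsf q_i\mapsto\mathsf p_i^\perp=i\,\partial/\partial\mathsf p_i$. Adding their outputs is multiplication. Hence
$$\mathcal D_\theta f=1.$$

Give $t$ degree $3$ and $\mathsf p_j$ degree $-j$. Every term of $1-\mathcal D_\theta$ raises the degree by at least one, and $t^k\mathsf p_1$ has degree $3k-1$. Inverting $\mathcal D_\theta$ by the geometric series gives the stated formula.

**Step 4. The first values for $\theta=1$.**

A diagram with one free output has a unique sink, which is a $\Gamma$-vertex. Removing it gives
$$\dim(\mathcal I_k\cap\mathcal G_k)=\sum_{a=3}^{2k}\langle\mu_a,f_{k,a}\rangle .$$
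Here $\mu_2=0$, $\mu_3=\mathsf s_{21}$, and $\mu_a=\mathsf s_{a-1,1}+\mathsf s_{a-2,2}$ for $a\ge4$.

For $k=1$ the sum is empty. For $k=2$ we have $f_{2,4}=\mathsf s_4+\mathsf s_{22}$ and $f_{2,3}=\mathsf h_1\mathsf h_2$. This gives $1+1=2$, in agreement with [BGHZ].

For $k=3$, there are four acyclic diagrams on three $g$-vertices with two edges, and four with three edges. Adding the diagrams with one $\Gamma$-vertex gives the following table.

| $a$ | $f_{3,a}$ | $\langle\mu_a,f_{3,a}\rangle$ |
|---|---|---|
| 6 | $\mathsf s_6+\mathsf s_{42}+\mathsf s_{222}$ | $1$ |
| 5 | $\mathsf h_1\mathsf h_2^2$ | $4$ |
| 4 | $2\mathsf h_2^2+f_{2,4}+\mathsf h_1^2\mathsf h_2+\mathsf h_1\mu_3^\perp f_{3,6}$ | $4+1+3+5$ |
| 3 | $4\mathsf h_1\mathsf h_2+\mathsf h_1\mu_4^\perp f_{3,6}+\mathsf h_1\mu_3^\perp f_{3,5}+\mathsf h_2\mu_3^\perp f_{2,4}$ | $4+4+10+1$ |

The total is $37$. ∎
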